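\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\parskip \medskipamount
\setlist[enumerate]{noitemsep,topsep=0pt,label=(\roman*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\PR}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\trel}{T_{\mathrm{rel}}}
\newcommand{\tmix}{T_{\mathrm{mix}}}

\begin{document}

\title{A height function for the triangulation walk,\\ and a disproof of Aldous's $n^{3/2}$ conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The \emph{triangulation walk} is the Markov chain on the triangulations of a convex $(n+1)$-gon that flips a uniformly chosen diagonal at each step. Aldous conjectured that its relaxation time has order $n^{3/2}$, which is the order of the lower bound of Molloy, Reed and Steiger. We disprove this conjecture by showing that the relaxation time and the mixing time are at least $cn^{1.63}$. The proof adapts the height function that Stauffer introduced for lattice triangulations. We use a height function to define a random coarse-graining of triangulations, show that it contracts the Dirichlet form of every function, and iterate. The same method shows that the macroscopic shape of the triangulation does not move during $o(n^{1.63})$ steps, and that the exponent of the branch-rotation chain on cladograms also exceeds $3/2$.
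\newline
MSC 2020 \emph{subject classifications.} Primary 60J10; Secondary 60C05, 05C81, 68Q87.
\end{abstract}

\section{Introduction}\label{sec:intro}
Take a convex polygon with $n+1$ sides. A triangulation of it is a maximal set of non-crossing diagonals, and always consists of $n-2$ diagonals. Let $\Omega_n$ denote the set of triangulations. Each diagonal of a triangulation separates two triangles that together form a quadrilateral. To \emph{flip} the diagonal is to exchange it for the other diagonal of this quadrilateral. Flips turn $\Omega_n$ into a connected regular graph, the graph of the associahedron. In the dual picture, $\Omega_n$ is the set of binary trees with $n$ leaves, and flips are tree rotations.

The \emph{triangulation walk} is the simple random walk on this graph, and its stationary distribution is uniform. Molloy, Reed and Steiger~\cite{MRS} found a bottleneck showing that the walk needs at least order $n^{3/2}$ steps to equilibrate. Aldous~\cite{Aldous03} conjectured that the relaxation time is of exactly this order. Since then the upper bound has been improved several times, most recently to $n^2$ up to logarithmic factors~\cite{AFST}. As far as we know, the lower bound has never been improved.

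\paragraph{Our contribution.}
We show that the conjecture is false, and that it fails by a power of $n$: the relaxation time is at least $cn^{1.63}$ (Theorem~\ref{thm:main}). This is not caused by a small set of exceptional states. For the stationary walk, the tree spanned by any bounded number of random sides is unlikely to change in $o(n^{1.63})$ steps (Theorem~\ref{thm:frozen}). We also prove a lower bound $cn^{3/2+\epsilon}$ for the branch-rotation chain on cladograms, the other chain in Aldous's problem (Theorem~\ref{thm:clado}).

Our starting point is an idea of Stauffer~\cite{Stauffer} for lattice triangulations. He attaches to each ground state edge $g$ a \emph{height}, which is a weighted count of the crossing edges that must be flipped away before $g$ can appear. The weights are chosen so that the flips that raise the height are paid for by the flips that lower it. The resulting estimate is local, and holds whatever the boundary condition.

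Here is an informal account of how we use this idea. Fix four well-separated sides of the polygon. A triangulation splits them into two pairs, in one of two ways. Let $d\geq1$ be the number of diagonals that separate the two pairs. These are the diagonals that obstruct the other pairing, and the pairing can only change when $d=1$. This event has probability of order $n^{-1/2}$, which explains the exponent $3/2$. However, the number of flips that change $d$ is of order $d$, and the increasing and decreasing flips balance when the height is taken to be $\log d$. The height is thus logarithmic, where Stauffer's is exponential, and we use it as a test function rather than as a supermartingale. Giving it a sign according to the pairing already gains a factor $\log n$ in the lower bound.

To gain a power of $n$, we attach such a height to every diagonal of a coarser triangulation at once, and forget the diagonals of small height. Our main estimate (Theorem~\ref{thm:contraction}) says that this operation contracts the Dirichlet form. As in~\cite{Stauffer}, the estimate is local and is insensitive to the rest of the configuration. It therefore holds for every function, and can be applied again at each scale.

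\paragraph{Motivation and previous works.}
The triangulation walk is a basic example of a local Markov chain on a Catalan family. Polynomial mixing was proved by Molloy, Reed and Steiger~\cite{MRS}, and McShine and Tetali~\cite{MT} obtained the bound $O(n^5\log n)$. Eppstein and Frishberg~\cite{EF} improved it to $O(n^3\log^3n)$. The current record, $\widetilde O(n^2)$ for both the relaxation time and the mixing time, is due to Alev, Frishberg, Sarantis and Tetali~\cite{AFST}. Eppstein and Frishberg also showed that the edge expansion of the flip graph is $\Omega(1/(\sqrt n\log n))$. So no bottleneck set can give a lower bound beyond $n^{3/2}\log n$, and in particular Theorem~\ref{thm:main} cannot be proved in that way.

For the related flip chain on dyadic tilings, Cannon, Levin and Stauffer~\cite{CLS} obtained a lower bound with a non-trivial exponent from a recursively defined test function. Turning a gain in resistance at one scale into a change of exponent is familiar from the work of Barlow and Bass~\cite{BB} on the Sierpi\'nski carpet. Two ingredients of our coarse-graining are also known. The fact that sampling leaves of a uniform binary tree gives a uniform binary tree underlies R\'emy's algorithm~\cite{Remy}. Resampling a randomly chosen part of a configuration is a block dynamics, close in spirit to the field dynamics of~\cite{CFYZ}.

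\section{Notation and statement of main result}\label{sec:results}
We distinguish one side of the polygon, call it the \emph{root}, and give it the label $0$. We identify a triangulation with its dual plane tree. The leaves of this tree are the $n+1$ sides, its other vertices have degree three, and its internal edges are the diagonals. The tree has $2n-1$ edges in total. Left and right are understood as seen when moving away from the root.

Let $\Omega_n^*$ be the set of triangulations in which the $n$ non-root sides carry the labels $1,\dots,n$ in some order. Flips do not move the labels. We write $\sigma^x$ for the result of flipping the diagonal $x$ of $\sigma$. For a function $f$ on $\Omega_n$ or on $\Omega_n^*$, define the Dirichlet form
\[
   \cE_n(f)=\frac12\,\E\sum_{x}\big(f(\sigma^x)-f(\sigma)\big)^2,
\]
where $\sigma$ is uniform and $x$ runs over the diagonals of $\sigma$. The relaxation time of the triangulation walk is the inverse of its spectral gap, that is,
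\begin{equation}
   \trel(n)=(n-2)\,\sup\left\{\frac{\Var(f)}{\cE_n(f)}\colon f\colon\Omega_n\to\mathbb{R}\text{ non-constant}\right\}.
   \label{eq:var}
\end{equation}
We denote by $\tmix(n)$ the time needed to come within total variation distance $1/4$ of the uniform distribution from the worst starting state.

\begin{theorem}\label{thm:main}
   There is a constant $c>0$ such that, for all large $n$,
   \[
      \trel(n)\geq c\,n^{1.63}\qquad\text{and}\qquad \tmix(n)\geq c\,n^{1.63}.
   \]
\end{theorem}

We now define the coarse-graining. Let $3\leq k\leq n$ and $\sigma\in\Omega_n^*$. Take the subtree of $\sigma$ spanned by the leaves $0,1,\dots,k$ and suppress its vertices of degree two. The result is an element $\sigma|_k$ of $\Omega_k^*$, which we call the \emph{skeleton} and usually denote by $\tau$. Every edge $e$ of $\tau$ corresponds to a path of $\sigma$. We let $d_e\geq1$ be the number of edges in this path, and call it the \emph{crossing number} of $e$. When $e$ is a diagonal of $\tau$, it counts the diagonals of $\sigma$ that split the sides $0,\dots,k$ in the same way as $e$.

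Set
\begin{equation}
   h=\sum_{d=2}^{400}\frac1{d+6},\qquad
   b(d)=\begin{cases}\dfrac{1}{h(d+6)}&\text{if }2\leq d\leq 400,\\ 0&\text{otherwise,}\end{cases}
   \qquad a(d)=\sum_{j>d}b(j).
   \label{eq:defa}
\end{equation}
The \emph{height} of a diagonal $e$ of $\tau$ is $1-a(d_e)$. It vanishes when $d_e=1$, grows logarithmically, and equals $1$ when $d_e\geq400$.

A \emph{partial triangulation} $\rho$ of the labelled $(k+1)$-gon is a set of non-crossing diagonals. It cuts the polygon into \emph{cells}. In expressions such as $\rho\subseteq\tau$ and $\tau\setminus A$, we regard $\tau$ as its set of diagonals, with the labels of the sides kept fixed. The \emph{coarse-graining} of $\sigma\in\Omega_n^*$ to size $k$ is the random element $\tau'$ of $\Omega_k^*$ obtained as follows.
\begin{enumerate}
   \item Compute the skeleton $\tau=\sigma|_k$ and its crossing numbers.
   \item Delete each diagonal $e$ of $\tau$ independently with probability $a(d_e)$.
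   \item Triangulate the resulting cells independently and uniformly at random.
\end{enumerate}
For $f\colon\Omega_k^*\to\mathbb{R}$, define $Q_{n,k}f\colon\Omega_n^*\to\mathbb{R}$ by
\[
   Q_{n,k}f(\sigma)=\E\big(f(\tau')\mid\sigma\big).
\]

\begin{theorem}\label{thm:contraction}
   Let $K=2^{28}$. For all $k\geq3$, all $n\geq Kk$ and all $f\colon\Omega_k^*\to\mathbb{R}$,
   \[
      \cE_n(Q_{n,k}f)\leq K^{-0.63}\,\cE_k(f).
   \]
\end{theorem}

Omitting steps (ii) and (iii) would give the factor $K^{-1/2}$, which corresponds to the conjectured exponent. We have not tried to optimize the numerical constants.

\section{Skeletons and decorations}\label{sec:skeleton}
Fix $3\leq k\leq n$. Let $\sigma\in\Omega_n^*$ and let $e$ be an edge of $\tau=\sigma|_k$. At each of the $d_e-1$ interior vertices of the path of $e$ there hangs a binary tree, either to the left or to the right. All its leaves have labels larger than $k$. The \emph{decoration} of $e$ is the ordered list of these $d_e-1$ trees, together with their directions (left or right). This gives a bijection between $\Omega_n^*$ and the pairs consisting of a skeleton $\tau\in\Omega_k^*$ and a family of $2k-1$ decorations in which each of the labels $k+1,\dots,n$ is used exactly once.

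\begin{lemma}\label{lem:law}
   Let $\sigma$ be uniform on $\Omega_n^*$ and let $\tau=\sigma|_k$. Then:
   \begin{enumerate}
      \item\label{it:unif} $\tau$ is uniform on $\Omega_k^*$.
      \item\label{it:exch} Given $\tau$, the crossing numbers are exchangeable, with a law that does not depend on $\tau$. Given $\tau$ and the crossing numbers, the directions of the hanging trees are independent and uniform.
      \item\label{it:small} For any $m\leq2k-2$ distinct edges $e_1,\dots,e_m$ of $\tau$ and any integers $\ell_1,\dots,\ell_m\geq1$,
      \[
         \PR\big(d_{e_1}=\ell_1,\dots,d_{e_m}=\ell_m\mid\tau\big)\leq(k/n)^{m/2}.
      \]
   \end{enumerate}
\end{lemma}
\begin{proof}
   The set of admissible families of decorations does not depend on $\tau$. It is invariant under permuting the $2k-1$ decorations and under changing the direction of any hanging tree. This gives~\ref{it:unif} and~\ref{it:exch}.

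   For~\ref{it:small}, fix an edge $e_0$ of $\tau$ other than $e_1,\dots,e_m$. Given a family with $d_{e_i}=\ell_i$ for all $i$, move the lists of $e_1,\dots,e_m$, in this order, to the front of the list of $e_0$. This map is injective because the lengths $\ell_i-1$ of the moved lists are known. It is therefore enough to treat the case $\ell_1=\dots=\ell_m=1$.

   Plane binary trees, counted by non-root leaves, have generating function $B(z)=(1-\sqrt{1-4z})/2$. So decorations have generating function $1/(1-2B(z))=(1-4z)^{-1/2}$. Put $j=n-k$. The number of families of $r$ decorations on $j$ labelled leaves is
   \begin{equation}
      D(r)=j!\,[z^j](1-4z)^{-r/2}=2^j\,r(r+2)\cdots(r+2j-2).
      \label{eq:count}
   \end{equation}
   For $2\leq r\leq2k-1$ we get
   \[
      \frac{D(r-1)}{D(r)}=\prod_{i=0}^{j-1}\left(1-\frac1{r+2i}\right)
      \leq\exp\left(-\int_0^j\frac{du}{r+2u}\right)=\sqrt{\frac{r}{r+2j}}\leq\sqrt{\frac kn}.
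   \]
   The probability to be bounded is $D(2k-1-m)/D(2k-1)$, which is a product of $m$ such ratios.
\end{proof}

From now on we write
\begin{equation}
   p=\sqrt{k/n}\qquad\text{and}\qquad q=p\sum_{d\geq1}a(d).
   \label{eq:pq}
\end{equation}
Interchanging the order of summation in~\eqref{eq:defa}, and using $h\geq\log(407/8)>3.92$, gives
\[
   \sum_{d\geq1}a(d)=\sum_{j=2}^{400}\frac{j-1}{h(j+6)}=\frac{399}{h}-7<95.
\]
Hence
\begin{equation}
   p\leq2^{-14}\quad\text{and}\quad q\leq0.006\qquad\text{whenever }n\geq Kk.
   \label{eq:qsmall}
\end{equation}

The next lemma says that the coarse-graining preserves the uniform distribution, and that it rarely changes the tree $\sigma|_3$ spanned by the leaves $0,1,2,3$.

\begin{lemma}\label{lem:preserve}
   Let $\sigma$ be uniform on $\Omega_n^*$ and let $\tau'$ be its coarse-graining to size $k$. Then $\tau'$ is uniform on $\Omega_k^*$. If $q\leq1/2$, then also
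   \[
      \PR\big(\tau'|_3\neq\sigma|_3\big)\leq\sqrt{3/k}.
   \]
\end{lemma}
\begin{proof}
   By Lemma~\ref{lem:law}\ref{it:exch}, the conditional probability given $\tau$ that the set of deleted diagonals equals $A$ depends only on $|A|$. So, conditionally on the partial triangulation $\rho$ that remains, $\tau$ is uniform among the triangulations containing $\rho$. The same is true of $\tau'$. Hence $\tau'$ has the same law as $\tau$, which is uniform.

   The tree $\sigma|_3=\tau|_3$ has one internal edge, which corresponds to a path of diagonals in $\tau$. If one of these diagonals is not deleted, then it belongs to $\tau'$ and forces $\tau'|_3=\tau|_3$. By Lemma~\ref{lem:law}\ref{it:small}, applied with $(k,3)$ in place of $(n,k)$, the path has any given length $\ell$ with probability at most $\sqrt{3/k}$. By the same lemma applied with $(n,k)$, the conditional probability given $\tau$ that $\ell$ specified diagonals are all deleted is at most $q^\ell$. The claim follows since $\sum_{\ell\geq1}q^\ell\leq1$.
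\end{proof}

\section{Flips and crossing numbers}\label{sec:flips}
We next describe what one flip of $\sigma$ does to the skeleton and to the crossing numbers.

\begin{proposition}\label{pro:flips}
   Let $\sigma\in\Omega_n^*$ and $\tau=\sigma|_k$. Every flip of $\sigma$ is of one of the following types.
   \begin{enumerate}
      \item\label{it:none} It changes neither $\tau$ nor the crossing numbers.
      \item\label{it:merge} It is a \emph{merge} along an edge $e$ of $\tau$, or the reverse of a merge. A merge along $e$ keeps $\tau$, decreases $d_e$ by one, and keeps the other crossing numbers. There is one merge along $e$ for each pair of consecutive trees in the decoration of $e$ that have the same direction.
      \item\label{it:transfer} It is a \emph{transfer} from an edge $e$ of $\tau$ to an adjacent edge $e'$. It keeps $\tau$, decreases $d_e$ by one, increases $d_{e'}$ by one, and keeps the other crossing numbers. Its reverse is a transfer from $e'$ to $e$. If $e$ is a diagonal with $d_e\geq2$, there are exactly two transfers from $e$.
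      \item\label{it:skel} It changes $\tau$ to $\tau^e$, for a diagonal $e$ with $d_e=1$. The new diagonal has crossing number $1$, and the other crossing numbers are kept.
   \end{enumerate}
\end{proposition}
\begin{proof}
   Let $S$ be the subtree of $\sigma$ spanned by the leaves $0,\dots,k$, before suppressing vertices. Each non-leaf vertex of $\sigma$ is incident to $0$, $2$ or $3$ edges of $S$, and we call this number its $S$-degree. Let $x$ be the diagonal being flipped. Four subtrees surround $x$. If they are $P_1,P_2,P_3,P_4$ in cyclic order, with $x$ separating $P_1,P_2$ from $P_3,P_4$, then the new diagonal separates $P_2,P_3$ from $P_4,P_1$. We go through the possible $S$-degrees of the two endpoints of $x$.

   If they are $(0,0)$, the flip takes place inside a hanging tree, and is of type~\ref{it:none}.

   If they are $(2,2)$, then $x$ lies on the path of some edge $e$, between two consecutive hanging trees. If these trees have opposite directions, the flip exchanges their order along the path, and is of type~\ref{it:none}. If they have the same direction, the flip joins them into a single hanging tree. This is a merge.

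   If they are $(0,2)$, then $x$ attaches a hanging tree with at least two leaves to $S$. The flip splits this tree into two consecutive hanging trees with the same direction, so it is the reverse of a merge.

   If they are $(2,3)$, then $x$ is the first or the last edge of the path of some $e$ with $d_e\geq2$. The flip moves the hanging tree at one endpoint of $x$ past the branch point at the other endpoint, onto the path of an adjacent edge $e'$. This is a transfer. If $e$ is a diagonal, both ends of its path are branch points, and each gives one transfer.

   If they are $(3,3)$, then $x$ is the whole path of a diagonal $e$. The flip acts on $\tau$ by flipping $e$, and leaves the other paths intact. This is type~\ref{it:skel}.

   Finally, the case $(0,3)$ cannot occur, since every edge at a vertex of $S$-degree $3$ belongs to $S$.
\end{proof}

\section{Proof of the contraction (Theorem~\ref{thm:contraction})}\label{sec:proof}
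Throughout this section we fix $3\leq k\leq n$ and $f\colon\Omega_k^*\to\mathbb{R}$, and write $Q=Q_{n,k}$. For a partial triangulation $\rho$, let $\bar f(\rho)$ be the average of $f$ over the triangulations that contain $\rho$. For $\tau\in\Omega_k^*$ and a vector $d=(d_e)$ of positive integers indexed by the edges of $\tau$, put
\begin{equation}
   F(\tau,d)=\sum_{A\subseteq\tau}\ \prod_{e\in A}a(d_e)\prod_{e\in\tau\setminus A}\big(1-a(d_e)\big)\ \bar f(\tau\setminus A).
   \label{eq:defF}
\end{equation}
Then $Qf(\sigma)=F(\tau,d)$, where $\tau$ and $d$ are the skeleton and the crossing numbers of $\sigma$. Note that $F$ depends only on the crossing numbers of the diagonals.

\subsection{Proof overview}
The flips of $\sigma$ that change the skeleton do not change $Qf$, because a diagonal with crossing number $1$ is always deleted. The flips that do change $Qf$ only modify one or two deletion probabilities, and by small amounts. In Section~\ref{sec:deletions} we bound their total contribution in terms of the effect on $\bar f$ of deleting one more diagonal. In Section~\ref{sec:cells} we bound this effect by the Dirichlet form of $f$ inside one cell. Since deletions are rare, large cells contribute little, and in Section~\ref{sec:finish} we sum over the possible cells.

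\subsection{From flips to deletions}\label{sec:deletions}
Define $\beta(d)=\frac{d+6}2\,b(d)^2$. The increments $b$ in~\eqref{eq:defa} were chosen to make the sum of $\beta$ small:
\begin{equation}
   \sum_{d\geq1}\beta(d)=\frac1{2h}.
   \label{eq:beta}
\end{equation}
For a set $A$ of diagonals of $\tau$ and for $e\in A$, let
\begin{equation}
   w(|A|)=\E\bigg(\beta(d_e)\prod_{e'\in A\setminus\{e\}}a(d_{e'})\prod_{e'\in\tau\setminus A}\big(1-a(d_{e'})\big)\ \bigg|\ \tau\bigg).
   \label{eq:defw}
\end{equation}
By Lemma~\ref{lem:law}\ref{it:exch}, the right-hand side depends only on $|A|$, as the notation indicates. In particular, it does not depend on the choice of $e\in A$.

\begin{lemma}\label{lem:deletions}
   With $\tau$ uniform on $\Omega_k^*$, we have
   \[
      \cE_n(Qf)\leq\E\sum_{\emptyset\neq A\subseteq\tau}w(|A|)\sum_{e\in A}\Big(\bar f\big((\tau\setminus A)\cup\{e\}\big)-\bar f(\tau\setminus A)\Big)^2.
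   \]
\end{lemma}
\begin{proof}
   For an edge $e$ of $\tau$ with $d_e\geq2$, let $G_e(\sigma)=F(\tau,d)-F(\tau,d-\mathbf 1_e)$. Set $G_e(\sigma)=0$ if $d_e=1$. Then $G_e(\sigma)=0$ also when $e$ is not a diagonal.

   The form $\cE_n(Qf)$ equals $1/|\Omega_n^*|$ times the sum of $(Qf(\sigma)-Qf(\sigma'))^2$ over the unordered pairs $\{\sigma,\sigma'\}$ that differ by a flip. We treat the four types of Proposition~\ref{pro:flips}.

   Type~\ref{it:none} contributes nothing. Neither does type~\ref{it:skel}. Indeed, as $a(1)=1$, the flipped diagonal is deleted with probability one in both skeletons, and the other diagonals and their crossing numbers are the same.

   A pair of type~\ref{it:merge} contributes $G_e(\sigma)^2$, where $\sigma$ is the element of the pair from which the flip is a merge along $e$.

   For a pair of type~\ref{it:transfer}, suppose that $\sigma'$ is obtained from $\sigma$ by a transfer from $e$ to $e'$. Their crossing numbers satisfy $d-\mathbf 1_e=d'-\mathbf 1_{e'}$. Hence
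   \[
      \big(Qf(\sigma)-Qf(\sigma')\big)^2=\big(G_e(\sigma)-G_{e'}(\sigma')\big)^2\leq2G_e(\sigma)^2+2G_{e'}(\sigma')^2.
   \]
   We charge the first term to the transfer from $e$ in $\sigma$, and the second to the transfer from $e'$ in $\sigma'$.

   Let $e$ be a diagonal with $d_e\geq2$. By Lemma~\ref{lem:law}\ref{it:exch}, the expected number of merges along $e$, given $\tau$ and $d$, is $(d_e-2)/2$. There are two transfers from $e$, each charged $2G_e^2$. Since $G_e$ is a function of $\tau$ and $d$, we obtain
   \begin{equation}
      \cE_n(Qf)\leq\E\sum_{e\in\tau}\left(\frac{d_e-2}2+4\right)G_e(\sigma)^2=\E\sum_{e\in\tau}\frac{d_e+6}2\,G_e(\sigma)^2.
      \label{eq:charge}
   \end{equation}

   The expression~\eqref{eq:defF} is affine in $a(d_e)$, and $a(d_e-1)-a(d_e)=b(d_e)$. Therefore
   \[
      G_e(\sigma)=b(d_e)\sum_{A\ni e}\ \prod_{e'\in A\setminus\{e\}}a(d_{e'})\prod_{e'\in\tau\setminus A}\big(1-a(d_{e'})\big)\,
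      \Big(\bar f\big((\tau\setminus A)\cup\{e\}\big)-\bar f(\tau\setminus A)\Big).
   \]
   This also holds when $d_e=1$, since $b(1)=0$. The products sum to one over the sets $A\ni e$. We apply Jensen's inequality to this sum, insert the result in~\eqref{eq:charge}, and average over $d$ given $\tau$. By~\eqref{eq:defw} and Lemma~\ref{lem:law}\ref{it:unif}, this gives the stated bound.
\end{proof}

\subsection{Handling one cell}\label{sec:cells}
For $m\geq1$, let $\gamma_m$ be the smallest constant such that $\Var(g)\leq\gamma_m\,\cE_{m+2}(g)$ for every function $g$ on the triangulations of an $(m+3)$-gon. These triangulations have $m$ diagonals. Their number is the Catalan number $C_{m+1}=\frac1{m+2}\binom{2m+2}{m+1}$.

\begin{lemma}\label{lem:gamma}
   We have $\gamma_1=1/2$, $\gamma_2<0.73$, and $\gamma_m\leq mC_{m+1}/2$ for all $m$.
\end{lemma}
\begin{proof}
   The constant $\gamma_m$ is the inverse of the smallest positive eigenvalue of the Laplacian of the flip graph. This graph is a single edge for $m=1$ and a $5$-cycle for $m=2$. The eigenvalues are $2$ and $2-2\cos(2\pi/5)>1.38$, respectively.

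   In general, the flip graph has diameter at most $2m$, since every triangulation is within $m$ flips of the fan at a fixed vertex. Applying the Cauchy--Schwarz inequality along a shortest path from a minimum of $g$ to a maximum of $g$, we get
   \[
      \Var(g)\leq\tfrac14(\max g-\min g)^2\leq\frac{2m}4\sum_{\{\eta,\eta'\}}\big(g(\eta)-g(\eta')\big)^2=\frac m2\,C_{m+1}\,\cE_{m+2}(g),
   \]
   where the sum is over the edges of the flip graph.
\end{proof}

\begin{lemma}\label{lem:cell}
   Let $\rho$ be a partial triangulation and let $R$ be a cell of $\rho$ with $m+3$ sides, where $m\geq1$. For $\tau\supseteq\rho$, write $\tau_R$ for the set of the $m$ diagonals of $\tau$ inside $R$. Then
   \[
      \sum_{\tau\supseteq\rho}\ \sum_{e\in\tau_R}\big(\bar f(\rho\cup\{e\})-\bar f(\rho)\big)^2
      \leq\frac{m\gamma_m}2\sum_{\tau\supseteq\rho}\ \sum_{e\in\tau_R}\big(f(\tau^e)-f(\tau)\big)^2.
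   \]
\end{lemma}
\begin{proof}
   Let $\tau$ be uniform among the triangulations containing $\rho$, and write both sides as expectations. The triangulation $\tau_R$ of $R$ is uniform, and is independent of the triangulations of the other cells. Put $g(\tau_R)=\E(f(\tau)\mid\tau_R)$. Then $\bar f(\rho)=\E g$ and $\bar f(\rho\cup\{e\})=\E(g\mid e\in\tau_R)$. Summing over all diagonals $e$ of $R$ and using Jensen's inequality,
   \[
      \sum_e\PR(e\in\tau_R)\big(\E(g\mid e\in\tau_R)-\E g\big)^2
      \leq\E\sum_{e\in\tau_R}(g-\E g)^2=m\Var(g)\leq m\gamma_m\,\cE_{m+2}(g).
   \]
   A flip inside $R$ does not affect the other cells. So $g(\tau_R^e)-g(\tau_R)=\E\big(f(\tau^e)-f(\tau)\mid\tau_R\big)$, and a second application of Jensen's inequality gives
   \[
      \cE_{m+2}(g)\leq\frac12\,\E\sum_{e\in\tau_R}\big(f(\tau^e)-f(\tau)\big)^2.\qedhere
   \]
\end{proof}

\subsection{Finishing the proof}\label{sec:finish}
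Call a set of diagonals of $\tau$ \emph{connected} if it is connected as a set of edges of the tree $\tau$. The cells of $\tau\setminus A$ that are not triangles correspond to the connected components of $A$. A component with $m$ elements gives a cell with $m+3$ sides.

Let $N_m$ be the number of connected sets of $m$ edges that contain a given edge in the infinite $3$-regular tree. The given edge has four neighbours. Each of them is either absent, or present with two further neighbours. So $\sum_mN_mx^{m-1}=C(x)^4$, where $C(x)=1+xC(x)^2$, and hence
\[
   N_m=\frac2{m+1}\binom{2m+2}{m-1}.
\]
In particular,
\begin{equation}
   N_1=1,\qquad N_2=4,\qquad N_3=14,\qquad \frac{N_{m+1}}{N_m}=\frac{(2m+2)(2m+3)}{m(m+4)}\leq4.
   \label{eq:N}
\end{equation}

\begin{proposition}\label{pro:general}
   With $p$ and $q$ as in~\eqref{eq:pq},
   \[
      \cE_n(Qf)\leq\frac p{2h}\,M(q)\,\cE_k(f),\qquad\text{where}\quad M(q)=\sum_{m\geq1}N_m\,m\gamma_m\,q^{m-1}.
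   \]
\end{proposition}
\begin{proof}
   We rewrite the bound of Lemma~\ref{lem:deletions} as a sum over the partial triangulations $\rho=\tau\setminus A$ with fewer than $k-2$ diagonals. Since $|A|=k-2-|\rho|$ is determined by $\rho$, this gives
   \[
      \cE_n(Qf)\leq\frac1{|\Omega_k^*|}\sum_\rho w(k-2-|\rho|)\sum_{\tau\supseteq\rho}\ \sum_{e\in\tau\setminus\rho}\big(\bar f(\rho\cup\{e\})-\bar f(\rho)\big)^2.
   \]
   Now apply Lemma~\ref{lem:cell} to each cell of $\rho$ that is not a triangle, and return to the variables $\tau$ and $A$. Writing $m(A,e)$ for the size of the component of $A$ that contains $e$, we obtain
   \begin{equation}
      \cE_n(Qf)\leq\frac12\,\E\sum_{e\in\tau}\big(f(\tau^e)-f(\tau)\big)^2\sum_{A\ni e}w(|A|)\,m(A,e)\,\gamma_{m(A,e)}.
      \label{eq:almost}
   \end{equation}

   Fix $\tau$ and $e$, and let $U$ be a connected set of $m$ diagonals that contains $e$. If $U$ is the component of $e$ in $A$, then $A\supseteq U$. We evaluate~\eqref{eq:defw} with $e$ as the distinguished diagonal and sum over all $A\supseteq U$. By Lemma~\ref{lem:law}\ref{it:small} and~\eqref{eq:beta},
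   \[
      \sum_{A\supseteq U}w(|A|)=\E\bigg(\beta(d_e)\prod_{e'\in U\setminus\{e\}}a(d_{e'})\ \bigg|\ \tau\bigg)
      \leq p^m\sum_d\beta(d)\,\Big(\sum_da(d)\Big)^{m-1}=\frac p{2h}\,q^{m-1}.
   \]
   There are at most $N_m$ choices of $U$. So the innermost sum in~\eqref{eq:almost} is at most $\frac p{2h}M(q)$, for every $\tau$ and $e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:contraction}]
   By~\eqref{eq:qsmall} we have $p\leq K^{-1/2}$ and $q\leq0.006$. We bound $M(q)$ using Lemma~\ref{lem:gamma} and~\eqref{eq:N}. The term $m=1$ equals $1/2$. The term $m=2$ is at most $4\cdot2\cdot0.73\,q<0.036$. For $m\geq3$, the $m$th term is at most
   \[
      u_m=\tfrac12N_m\,m^2\,C_{m+1}\,q^{m-1}.
   \]
   Here $u_3=882\,q^2<0.032$, and $u_{m+1}/u_m\leq4\cdot\frac{16}9\cdot4\,q<0.175$. Thus $\sum_{m\geq3}u_m<0.039$, and $M(q)<0.58$. Since $h>3.92$,
   \[
      \frac{M(q)}{2h}<\frac{0.58}{7.84}<0.075<2^{-3.64}=K^{-0.13}.
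   \]
   The theorem now follows from Proposition~\ref{pro:general}.
\end{proof}

\section{Direct consequences of the contraction}\label{sec:consequence}
For $n\geq3$ and $\sigma\in\Omega_n^*$, the tree $\sigma|_3$ has one of two shapes. Let $\psi(\sigma)=1$ if the rightmost of the leaves $1,2,3$ is the one that branches off first on the way from the root, and let $\psi(\sigma)=-1$ otherwise. By reflection symmetry, $\E\psi=0$. Iterating the coarse-graining shows that $\psi$ is close to a function of very small energy.

\begin{proposition}\label{pro:slow}
   For every $\delta>0$ there is a constant $C_\delta$ with the following property. For every $n\geq3$ there is a function $\Psi\colon\Omega_n^*\to[-1,1]$ such that
   \[
      \E|\Psi-\psi|\leq\delta\qquad\text{and}\qquad\cE_n(\Psi)\leq C_\delta\,n^{-0.63}.
   \]
\end{proposition}
\begin{proof}
   Choose an integer $n_*\geq3$ with $4\sqrt{3/n_*}\leq\delta$. For $n<n_*$ we may take $\Psi=\psi$, so assume that $n\geq n_*$. Let $J\geq0$ be the largest integer with $n/K^J\geq n_*$, and put $n_j=\lfloor n/K^{J-j}\rfloor$ for $0\leq j\leq J$. Then $n_J=n$, $n_j\geq Kn_{j-1}$, and $n_*\leq n_0<Kn_*$. Define
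   \[
      \Psi=Q_{n_J,n_{J-1}}\cdots Q_{n_1,n_0}\,\psi,
   \]
   where $\psi$ is regarded as a function on $\Omega_{n_0}^*$. Trivially $\cE_{n_0}(\psi)\leq2n_0$. Since $K^J>n/(Kn_*)$, Theorem~\ref{thm:contraction} gives
   \[
      \cE_n(\Psi)\leq2n_0K^{-0.63J}\leq2(Kn_*)^{1.63}\,n^{-0.63}.
   \]

   Let $\sigma_J$ be uniform on $\Omega_n^*$, and let $\sigma_{j-1}$ be the coarse-graining of $\sigma_j$ to size $n_{j-1}$. Then $\Psi(\sigma_J)=\E(\psi(\sigma_0)\mid\sigma_J)$. By Lemma~\ref{lem:preserve} and~\eqref{eq:qsmall}, every $\sigma_j$ is uniform, and
   \[
      \E|\Psi-\psi|\leq2\,\PR\big(\sigma_0|_3\neq\sigma_J|_3\big)\leq2\sum_{j=0}^{J-1}\sqrt{3/n_j}\leq4\sqrt{3/n_*}\leq\delta.\qedhere
   \]
\end{proof}

To obtain a test function on $\Omega_n$ we have to average over the labels. Let $\varphi_n\colon\Omega_n\to[-1,1]$ be the average of $\psi$ over all labellings. We check that it does not become negligible as $n$ grows.

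\begin{lemma}\label{lem:variance}
   There is $c_0>0$ such that $\E|\varphi_n|\geq c_0$ for all large $n$.
\end{lemma}
\begin{proof}
   Let $r$ be a large fixed integer and let $\sigma$ be uniform on $\Omega_n^*$. Let $H$ be the event that the tree spanned by the root and the leaves $4,\dots,r+3$ is a \emph{left comb}. This is the tree consisting of a spine of $r$ edges from the root to the leftmost leaf, with $r-1$ pendant edges attached to the right of the spine. By Lemma~\ref{lem:law}\ref{it:unif} and the symmetry of the labels, $\PR(H)$ is positive and does not depend on $n$.

   Given the comb, the leaves $1,2,3$ form a uniform family of decorations of its $2r-1$ edges. By~\eqref{eq:count} there are $8(2r-1)(2r+1)(2r+3)$ such families. In $8(2r-1)(2r-2)(2r-3)$ of them the three leaves hang from three different edges. So, up to an error $O(1/r)$ in total variation, each of the three leaves independently chooses a uniform position along the spine, then the spine edge or the pendant edge at this position with equal probability, and then a uniform direction.

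   A leaf placed in this way lies to the right of the spine with probability $3/4$, independently of its position. When the three positions are distinct, $\psi=1$ exactly when the leaf nearest to the root lies to the right. Hence $\E(\psi\mid H)=1/2+O(1/r)$. Fix $r$ so that this is at least $1/4$.

   Now choose three non-root leaves uniformly at random, independently of $\sigma$. The sign of the tree that they span with the root has conditional mean $\varphi_n$ given $\sigma$. With probability $1-O(r/n)$ they avoid the leaves $4,\dots,r+3$. In that case this sign has the same joint law with $H$ as $\psi$ does. Therefore
   \[
      \E|\varphi_n|\geq\E(\varphi_n\mathbf 1_H)\geq\PR(H)/4-O(r/n).\qedhere
   \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
   Take $\Psi$ from Proposition~\ref{pro:slow} with $\delta=c_0/4$, and let $\Phi\colon\Omega_n\to\mathbb{R}$ be its average over all labellings. Flips do not move the labels, so Jensen's inequality gives
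   \[
      \cE_n(\Phi)\leq\cE_n(\Psi)\leq C_\delta\,n^{-0.63}\qquad\text{and}\qquad\E|\Phi-\varphi_n|\leq\delta.
   \]
   Since $\E\varphi_n=0$, we have $|\E\Phi|\leq\delta$. For large $n$, Lemma~\ref{lem:variance} then gives
   \[
      \Var(\Phi)\geq\big(\E|\Phi-\E\Phi|\big)^2\geq(c_0-2\delta)^2=c_0^2/4.
   \]
   The bound on $\trel(n)$ follows from~\eqref{eq:var}. The bound on $\tmix(n)$ follows from the general inequality $\tmix\geq(\trel-1)\log2$ for reversible, irreducible and aperiodic chains~\cite[Theorem~12.5]{LP}. (The walk is aperiodic for $n\geq4$, because the flip graph contains a $5$-cycle.)
\end{proof}

Proposition~\ref{pro:slow} also shows that nothing happens at the macroscopic level on the conjectured time scale.

\begin{theorem}\label{thm:frozen}
   Fix $r\geq4$ and let $t=t(n)=o(n^{1.63})$. Let $(X_s)_{s\geq0}$ be the triangulation walk on $\Omega_n$ started from the uniform distribution, and choose $r$ sides of the polygon uniformly at random, independently of the walk. With probability tending to $1$, these sides span the same tree in $X_0$ and in $X_t$.
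\end{theorem}
\begin{proof}
   A binary tree is determined by the subtrees spanned by its sets of four leaves. By a union bound we may therefore assume that $r=4$. By rotation invariance we may assume that one of the four sides is the root. Label the non-root sides uniformly at random, and let the other three sides be those labelled $1,2,3$. The probability that the two trees differ is then $\frac12\E|\psi(X_t)-\psi(X_0)|$.

   Let $\delta>0$ and take $\Psi$ from Proposition~\ref{pro:slow}. The walk on $\Omega_n^*$ is reversible, and $1-\lambda^t\leq t(1-\lambda)$ for all $\lambda\in[-1,1]$. The spectral decomposition thus gives
   \[
      \E\big(\Psi(X_t)-\Psi(X_0)\big)^2\leq\frac{2t}{n-2}\,\cE_n(\Psi)\longrightarrow0.
   \]
   So the probability that the trees differ is at most $\delta+o(1)$, and $\delta$ was arbitrary.
\end{proof}

\section{Application to cladograms}\label{sec:clado}
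A \emph{cladogram} is a tree with leaves labelled $0,1,\dots,n$, whose other vertices have degree three, and with no planar embedding specified. The four subtrees around an internal edge can be split into two pairs in three ways. A \emph{branch rotation}, also called a nearest-neighbour interchange, replaces the current pairing by one of the other two. The \emph{branch-rotation chain} performs one of the $2(n-2)$ available rotations uniformly at random. Its stationary distribution is uniform.

\begin{theorem}\label{thm:clado}
   There are constants $c,\epsilon>0$ such that, for all large $n$, the relaxation time of the branch-rotation chain is at least $c\,n^{3/2+\epsilon}$.
\end{theorem}
\begin{proof}
   Define $\cE_n$ as before, with the sum running over all rotations. Define the skeleton and the crossing numbers as before. In the coarse-graining, deleting an internal edge now means contracting it. Each resulting vertex of degree $m+3$ is replaced by a uniform cladogram on its $m+3$ branches. We list the changes needed in Sections~\ref{sec:skeleton}--\ref{sec:proof}.

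   \emph{Decorations.} Hanging trees no longer have a direction. Their exponential generating function is $1-\sqrt{1-2z}$, so that of a decoration is $(1-2z)^{-1/2}$. This only removes the factor $2^j$ from~\eqref{eq:count}. Lemmas~\ref{lem:law} and~\ref{lem:preserve} therefore hold, without the statement about directions.

   \emph{Rotations.} The four types in Proposition~\ref{pro:flips} are the same, and only their numbers change. At an edge between two consecutive hanging trees, one rotation exchanges the trees and the other merges them. At the first or last edge of a path, the two rotations move the hanging tree to the two other edges at the branch point. So an internal edge $e$ of the skeleton with $d_e\geq2$ has $d_e-2$ merges and four transfers. The weight $(d_e+6)/2$ in~\eqref{eq:charge} becomes $d_e+6$, and $\beta$ is doubled.

   \emph{Cells.} Lemma~\ref{lem:cell} holds with $\gamma_m$ replaced by the Poincar\'e constant $\gamma_m'$ for rotations of cladograms with $N=m+3$ leaves. For $m=1$ the rotation graph is a triangle, so $\gamma_1'=1/3$. We claim that $\gamma_m'$ is bounded by a polynomial in $m$. Aldous~\cite{Aldous00} proved that the chain which removes a uniform leaf, and reattaches it to a uniform edge, has relaxation time $O(N^3)$. Each move of that chain is a sequence of at most $N$ rotations, which carry the leaf along a path in the remaining tree. A given rotation is used by $O(N^2)$ moves, since such a move is determined by one of at most four leaves and by its initial and final edges. Both chains have the uniform stationary distribution, so the Cauchy--Schwarz inequality along these sequences gives $\gamma_m'=O(N^6)$.

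   With these changes, the proof of Proposition~\ref{pro:general} gives
   \[
      \cE_n(Q_{n,k}f)\leq\frac ph\,M'(q)\,\cE_k(f),\qquad M'(q)=\sum_{m\geq1}N_m\,m\gamma_m'\,q^{m-1}.
   \]
   The series converges for $q<1/4$, and $M'(0)=1/3$. Recall that $q\leq95p$. We can thus fix an integer $K'\geq K$ such that $M'(q)\leq1$ whenever $n\geq K'k$. Since $h>2$, for such $n$ and $k$ we have
   \[
      \cE_n(Q_{n,k}f)\leq\tfrac12(K')^{-1/2}\,\cE_k(f)=(K')^{-1/2-\epsilon}\,\cE_k(f),\qquad\text{where }\epsilon=\frac{\log2}{\log K'}.
   \]

   Finally, let $\psi$ be the indicator that some edge separates the leaves $1,2$ from the leaves $0,3$. It has variance $2/9$. Repeating the proof of Proposition~\ref{pro:slow} with $K'$ in place of $K$ and a small fixed $\delta$, we get a function $\Psi$ with $\Var(\Psi)\geq1/9$ and $\cE_n(\Psi)=O(n^{-1/2-\epsilon})$. The relaxation time is at least $2(n-2)\Var(\Psi)/\cE_n(\Psi)$, which proves the theorem.
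\end{proof}

\section{Open problems}\label{sec:problems}
\begin{itemize}
   \item Theorem~\ref{thm:main} and the upper bound of~\cite{AFST} leave the growth exponent of $\trel(n)$ between $1.63$ and $2$. We do not determine it, and we do not expect $1.63$ to be sharp. Does $\log\trel(n)/\log n$ converge, and is the limit smaller than $2$?
   \item Do the triangulation walk and the branch-rotation chain have the same exponent? Do they converge, on the correct time scale, to a process of continuum random trees?
   \item For the flip walk on triangulations of the sphere, Budzinski~\cite{Budzinski} proved a lower bound of order $n^{5/4}$ using short separating cycles. Can a height function improve that exponent too? Our argument relies on an exact way of restricting a uniform triangulation to a smaller one, and we know of no substitute on the sphere.
\end{itemize}

\end{document}
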